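\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Ko}{\mathcal{U}}
\newcommand{\Fo}{\mathcal{E}}
\newcommand{\Co}{\mathcal{D}}
\newcommand{\No}{\mathcal{N}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Analytic star products on Poisson manifolds}
\author{Claude}
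\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every real analytic Poisson manifold has a star product for which the analytic symbols form an algebra. Every complex Poisson manifold is quantized by an algebroid with the same growth condition. Locally, these products are classified by the Poisson structures which are themselves analytic symbols.
\end{abstract}

\section{Introduction}

The calculus of analytic symbols on a cotangent bundle goes back to Boutet de Monvel and Kr\'ee \cite{BoKr} and was developed in \cite{SKK}, \cite{SjAs}. Kashiwara \cite{Ka} and Polesello--Schapira \cite{PS} carried it to complex contact and symplectic manifolds. Deleporte \cite{Del} and Charles \cite{Ch} established it for the Berezin--Toeplitz product of an analytic K\"ahler manifold. In all these works the underlying structure is non-degenerate. An arbitrary Poisson bracket is quantized by Kontsevich's theorem \cite{K1}, but this theorem is formal and says nothing about the size of the coefficients.

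The purpose of this paper is to construct the analytic calculus for every Poisson bracket.

An example shows what one can hope for. On $\C^2$, consider the product $f\star g=\sum \frac{\hbar^n}{n!}\,\partial_\xi^nf\,\partial_x^ng$. For $f=(1-\xi)^{-1}$ and $g=(1-x)^{-1}$, its value at the origin is $\sum n!\,\hbar^n$. So the series diverges. Still, its growth is slow enough for a truncation at order $\ep/\hbar$ to be meaningful up to an exponentially small error. We will see that this is the general situation.

Let $X$ be a complex manifold. A series $\sum\hbar^nf_n$ of holomorphic functions is an \emph{analytic symbol} if locally $|f_n|\leqslant C^{n+1}n!$ for some $C$. These series form a sheaf $\Sy_X$. A \emph{star product} is an associative product $f\star g=fg+\sum_{n\geqslant1}\hbar^nB_n(f,g)$ with unit $1$, where the $B_n$ are bidifferential operators with holomorphic coefficients. It \emph{quantizes} the bivector field $\pi_0$ given by $\pi_0(df,dg)=B_1(f,g)-B_1(g,f)$. We call it \emph{analytic} if in local coordinates
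\begin{equation}\label{eq:def}
B_n(f,g)=\sum_{|\al|,|\be|\leqslant n}b_{n,\al,\be}\,\frac{\partial^\al f\,\partial^\be g}{\al!\,\be!},\qquad |b_{n,\al,\be}|\leqslant C^{n+1}n!,
\end{equation}
with $C$ locally uniform. This is the estimate isolated in \cite{Ch} for the Berezin--Toeplitz product. It implies that $\Sy_X$ is closed under $\star$.

An \emph{equivalence} from $\star$ to $\star'$ is a series $E=\id+\sum_{n\geqslant1}\hbar^nE_n$ of differential operators such that $E(f\star g)=Ef\star'Eg$. It is \emph{analytic} if $E$ and $E^{-1}$ preserve $\Sy_X$. A \emph{Poisson symbol} is a series $\pi=\sum\hbar^a\pi_a$ of bivector fields whose components are analytic symbols and which satisfies $[\pi,\pi]=0$. The main case is $\pi=\pi_0$. On a real analytic manifold, these definitions refer to holomorphic extensions to a complexification.

\begin{thm}\label{th:main}
Let $\pi$ be a Poisson symbol on $X$.
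\begin{enumerate}
\item If $X$ is an open set of $\C^N$, Kontsevich's star product $\star_\pi$ is analytic.
\item If $X$ is a real analytic manifold or a Stein manifold, there is an analytic star product on $X$ quantizing $\pi_0$. More precisely, every analytic connection on $TX$ determines such a product, and two connections give analytically equivalent products.
\item If $X$ is any complex manifold, there is an algebroid stack on $X$ whose sheaves of endomorphisms are locally isomorphic to $(\Sy_X,\star)$, with $\star$ an analytic star product quantizing $\pi_0$.
\end{enumerate}
\end{thm}

Locally, there are no other analytic star products.

\begin{thm}\label{th:normal}
Let $\star$ be an analytic star product on a polydisc of $\C^N$ centered at $0$. There is a unique pair $(\pi,E)$, where $\pi$ is a formal Poisson structure and $E$ is an equivalence from $\star$ to $\star_\pi$ fixing the coordinates $x^1,\dots,x^N$. On a neighborhood of $0$, $\pi$ is a Poisson symbol and $E$ is analytic.
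\end{thm}

\begin{rmk}$ $
\begin{enumerate}
\item Without growth conditions, these results are due to Kontsevich \cite{K1}, \cite{K2}; see also \cite{Ye} for algebroids. As a formal series, the product in the second assertion is the one of Cattaneo--Felder--Tomassini \cite{CFT}. Our contribution is the estimates.
\item The closest estimates we know for degenerate brackets are the following. Andler--Dvorsky--Sahi \cite{ADS} bounded Kontsevich's weights and proved a convergence result for linear Poisson structures. Cattaneo--Dherin--Felder \cite{CDF} proved that, for an analytic Poisson structure on $\R^N$, the part of $\star_\pi$ given by trees converges. We extend this to all loop orders in Proposition \ref{prop:loops}. Another line of work obtains convergent products for particular brackets by restricting the class of functions, see \cite{Wa}, \cite{BS}, \cite{EHW}. We are not aware of an earlier proof of \eqref{eq:def} for a general Poisson structure, even in one chart.
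\item The factor $n!$ is optimal for every $\pi_0\neq0$, cf.\ Proposition \ref{prop:sharp}. The bound means that the Borel transform of $f\star g$ converges near the origin. For the Moyal product, this is the starting point of \cite{GGS}, \cite{LSS}. It also gives numerical products which are associative up to $O(e^{-c/\hbar})$, cf.\ Proposition \ref{prop:trunc}.
\item We do not prove a global version of Theorem \ref{th:normal}. Nor do we prove the conjecture of \cite{K2} that the quantization of a quadratic Poisson structure converges up to isomorphism. In that case we only obtain a factorial bound for the structure constants.
\end{enumerate}
\end{rmk}

The method comes from \cite{Ch}. There, the estimate \eqref{eq:def} is first derived from an explicit formula. Then the unit of the algebra and the inverse of the Berezin transform are bounded by summing a Neumann series of operators acting on symbols. These operators are measured with seminorms of Sj\"ostrand \cite{SjProp}, which allow one derivative for each power of $\hbar$. We follow the same two steps. The explicit formula is now Kontsevich's sum over graphs, which we bound by B\'ezout's inequality and a count of in-degrees.

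In the second step two new difficulties appear. First, our equations are nonlinear: the one behind Theorem \ref{th:normal} contains graphs with arbitrarily many copies of the unknown $\pi$. Second, Kontsevich's product depends on the chart, and a variation of the chart is compensated by an operator having $n+1$ derivatives at order $\hbar^n$. The seminorms of \cite{Ch} do not allow this extra derivative. We deal with both points by writing the seminorms with a weight, as Nagumo \cite{Na} and Walter \cite{Wal} did for the Cauchy--Kovalevskaya theorem. Since a graph has no double edge, the sum over graphs is then an analytic map of a Banach space. And one integration in the space of charts recovers exactly the extra derivative.

In Section \ref{sec:calculus} we estimate the sums over graphs, which proves the first assertion of Theorem \ref{th:main}. The norms are introduced in Section \ref{sec:norms}. The other two assertions are proved in Section \ref{sec:global}, and Theorem \ref{th:normal} in Section \ref{sec:normal}. The appendix contains the three propositions quoted in the remark.

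\section{Symbolic calculus}\label{sec:calculus}

\subsection{Operators of factorial type}

Write a $q$-linear differential operator on an open set of $\C^N$ as
\[
T(u_1,\dots,u_q)=\sum_{\al_1,\dots,\al_q}t_{\al_1,\dots,\al_q}\prod_{i=1}^q\frac{\partial^{\al_i}u_i}{\al_i!},
\qquad\text{and set}\quad [T]=\sum\sup|t_{\al_1,\dots,\al_q}|.
\]
Its \emph{total order} is the largest $\sum|\al_i|$ which occurs. When the arguments or the values are tensors, the sums also run over the components. The norm of a tensor is the largest norm of a component.

Consider a series $\sum\hbar^nT_n$ of $q$-linear operators, with $T_n$ of order at most $n+1$ in each argument. We say that it has \emph{factorial type} if locally $[T_n]\leqslant C^{n+1}n!$. The number of coefficients of $T_n$ is at most exponential in $n$, so it is equivalent to bound each coefficient in this way. The next lemma is the device of \cite[Sections 4.1 and 6.2]{Ch}.

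\begin{lm}\label{lem:type}
The series has factorial type near a point $p$ if and only if for one, equivalently for any, small neighborhood $U$ of $p$, there are a neighborhood $U'\subset U$ of $p$ and $C>0$ such that
\[
\sup_{U'}|T_n(u_1,\dots,u_q)|\leqslant C^{n+1}n!\prod_i\sup_U|u_i|
\]
for all $n$ and all bounded holomorphic $u_i$.
\end{lm}

\begin{proof}
The condition is necessary by Cauchy's inequalities. It is sufficient because $t_{\al_1,\dots,\al_q}(z_0)$ is the value at $z_0$ of $T_n((z-z_0)^{\al_1},\dots,(z-z_0)^{\al_q})$.
\end{proof}

Hence the notion does not depend on coordinates or frames. Since $a!\,b!\leqslant(a+b)!$, a series of factorial type sends analytic symbols to analytic symbols. For the same reason, it keeps its type when an analytic symbol is inserted in one argument.

\subsection{Product formula}\label{sec:formula}

We recall the construction of \cite[Section 6]{K1}; the signs are discussed in \cite{AMM}. An admissible graph $\Gamma$ has $n\geqslant1$ numbered aerial vertices, $m$ numbered ground vertices and $s=2n+m-2$ numbered edges. Each edge goes from an aerial vertex to another vertex. Two edges with the same source have different targets.

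Put polyvector fields of $\C^N$ at the aerial vertices and functions at the ground vertices. Give each edge an index in $\{1,\dots,N\}$. At each vertex, take the component given by the outgoing edges and differentiate it according to the incoming edges. Multiplying over the vertices and summing over the $N^s$ choices of indices defines an operator $\Ko_\Gamma$.

The weight of $\Gamma$ is
\[
W_\Gamma=\frac{c_\Gamma}{(2\pi)^s}\int_{C_{n,m}}\bigwedge_{(p,q)\text{ edge}}d\varphi(p,q),\qquad\varphi(p,q)=\arg\frac{q-p}{q-\bar p}.
\]
Here $C_{n,m}$ is the space of configurations of $n$ points in the upper half-plane and $m$ increasing points on $\R$, modulo real translations and dilations. The constant $c_\Gamma$ is, up to sign, the inverse of the product of the factorials of the out-degrees. If a ground vertex receives no edge, then $W_\Gamma=0$, because the form comes from a space of lower dimension.

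Set $\Ko_n=\sum_\Gamma W_\Gamma\,\Ko_\Gamma$, the sum being over graphs with $n$ aerial vertices. We will use the following results of \cite[Sections 6 and 7]{K1}.
\begin{itemize}
\item[(K1)] $\Ko=(\Ko_n)$ is an $L_\infty$ quasi-isomorphism from polyvector fields to polydifferential operators. It commutes with linear changes of coordinates, and $\Ko_1$ is the Hochschild--Kostant--Rosenberg map.
\item[(K2)] For $n\geqslant2$, $\Ko_n$ vanishes if all its arguments are vector fields, or if one of them is a linear vector field.
\end{itemize}
The identities involved are between operators with constant coefficients, and the Hochschild differential is linear over functions. So these results hold for holomorphic data on an open set of $\C^N$, possibly depending on parameters.

For $k=0,1,2$ and $n\geqslant1$, consider $n$ bivector fields $\pi^i$, $k$ vector fields $\xi_i$ and $2-k$ functions $f_i$. Define the $(n+2)$-linear operator
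\[
T^k_n(\pi^1,\dots,\pi^n;\xi_1,\dots,\xi_k,f_1,\dots,f_{2-k})=\frac1{n!}\,\Ko_{n+k}(\xi_1,\dots,\xi_k,\pi^1,\dots,\pi^n)(f_1,\dots,f_{2-k}).
\]
We will need three series:
\begin{equation}\label{eq:series}
\begin{gathered}
f\star_\pi g=fg+\sum_{n\geqslant1}\hbar^nT^0_n(\pi,\dots,\pi;f,g),\\
A(\xi)f=\sum_{n\geqslant1}\hbar^nT^1_n(\pi,\dots,\pi;\xi,f),\qquad
F(\xi,\eta)=\sum_{n\geqslant1}\hbar^nT^2_n(\pi,\dots,\pi;\xi,\eta).
\end{gathered}
\end{equation}
The first is Kontsevich's product. We normalize it by $T^0_1(\pi;f,g)=\frac12\pi(df,dg)$.

\subsection{Main estimates}

An exponential bound for the weights, of the kind proved in \cite{ADS}, would be enough for us. The following form holds for every admissible graph.

\begin{lm}\label{lem:weight}
$|W_\Gamma|\leqslant1$.
\end{lm}

\begin{proof}
Fixing the first aerial point at $i$ identifies $C_{n,m}$ with an open set of $\R^s$. The angles of the edges define a map $\Phi:C_{n,m}\to(\R/\pi\Z)^s$. The condition $\varphi(p,q)=\theta$ modulo $\pi$ is the equation
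\[
\operatorname{Im}\bigl(e^{-i\theta}(q-p)(\bar q-p)\bigr)=0,
\]
which has degree at most two in the real coordinates. Its left-hand side is the product of $\sin(\varphi-\theta)$ by a nonvanishing function. So a point of a fiber of $\Phi$ at which $d\Phi$ is invertible is a nondegenerate zero of $s$ equations of degree at most two in $s$ variables. By B\'ezout's inequality, a fiber contains at most $2^s$ such points. The area formula gives $\int|\det d\Phi|\leqslant2^s\pi^s$.
\end{proof}

\begin{thm}\label{th:graphs}
The operator $T^k_n$ has constant coefficients and total order $2n+k$. Its order is at most $n+k$ in each argument, and at most $n+k-1$ in each bivector field. Moreover
\[
[T^k_n]\leqslant(108N^2)^{n+1}\,n!.
\]
\end{thm}

\begin{proof}
The graphs involved have $n+2$ vertices, $n+k$ of which are aerial, and $s=2n+k$ edges. A vertex receives at most one edge from each other aerial vertex. This gives the orders.

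If the in-degrees of $\Gamma$ are $j_1,\dots,j_{n+2}$, then $[\Ko_\Gamma]\leqslant N^s\prod j_i!$. A graph is determined by the targets of its edges, so at most $s!/\prod j_i!$ graphs have these in-degrees. There are $\binom{s+n+1}{n+1}$ sequences of in-degrees. By Lemma \ref{lem:weight},
\[
[T^k_n]\leqslant\frac{N^s}{n!}\,s!\binom{s+n+1}{n+1}\leqslant N^{2n+2}\frac{(3n+3)!}{n!\,(n+1)!}.
\]
It remains to use $(3n+3)!\leqslant27^{n+1}(n+1)!^3$ and $(n+1)^2\leqslant4^{n+1}$.
\end{proof}

\begin{cor}\label{cor:local}
Let $\pi$ be a Poisson symbol and $\xi,\eta$ holomorphic vector fields. Then $\star_\pi$ and $A(\xi)$ have factorial type. Their coefficients of $\hbar^n$ have order at most $n$ and $n+1$ respectively in each function. The series $F(\xi,\eta)$ is an analytic symbol. The bounds are locally uniform when the data depend holomorphically on parameters, $\pi$ being an analytic symbol in all the variables.
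\end{cor}

\begin{proof}
The coefficient of $\hbar^n$ in \eqref{eq:series} is the sum of the $T^k_j(\pi_{a_1},\dots,\pi_{a_j};\cdots)$ with $j+a_1+\dots+a_j=n$. There are at most $2^n$ terms. By Theorem \ref{th:graphs} and Cauchy's inequalities, the coefficients of each term are bounded by $C^{n+1}j!\,a_1!\cdots a_j!\leqslant C^{n+1}n!$.
\end{proof}

This proves the first assertion of Theorem \ref{th:main}.

\section{Norms of analytic symbols}\label{sec:norms}

Let $\delta:\C^M\to[0,1]$ be a Lipschitz function with compact support, and let $D=\{\delta>0\}$. For $f$ holomorphic on $D$, set $|f|_p=\sup_D\delta^p|f|$. This norm decreases with $p$. For $0<\rho\leqslant1$, let $\No_\rho$ be the Banach space of the series $f=\sum\hbar^af_a$ such that
\[
\|f\|:=\sum_{a\geqslant0}\frac{\rho^a}{a!}\,|f_a|_{2a}<\infty.
\]
Its elements are analytic symbols on $D$. Conversely, if $f$ is an analytic symbol near $\overline D$, then $\|f-f_0\|=O(\rho)$ as $\rho\to0$.

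\begin{lm}\label{lem:nagumo}
There is $C_0\geqslant1$, depending only on $\delta$, such that for any integer $a\geqslant0$ and any multi-index $\al$ of length $j$,
\[
\Bigl|\frac{\partial^\al f}{\al!}\Bigr|_{2a+j}\leqslant C_0^j\binom{a+j}{j}|f|_{2a}.
\]
\end{lm}

\begin{proof}
Let $L$ be a Lipschitz constant of $\delta$. On a disc centered at $z$ with radius $\delta(z)/(L(p+1))$, we have $\delta\geqslant\frac p{p+1}\delta(z)$. Cauchy's inequality gives Nagumo's estimate $|\partial_if|_{p+1}\leqslant eL(p+1)|f|_p$. Apply it $j$ times, and use $2a+i\leqslant2(a+i)$ and $j!\leqslant M^j\al!$.
\end{proof}

In the next statement, it is essential that the constant does not depend on the number of arguments.

\begin{prop}\label{prop:multi}
Let $T$ be a $q$-linear differential operator on $D$, of order at most $n$ in each argument and of total order at most $2n$. Then
\[
\|\hbar^nT(f^1,\dots,f^q)\|\leqslant(C_0^2\rho)^n\,\frac{[T]}{n!}\,\prod_{i=1}^q\|f^i\|.
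\]
\end{prop}

\begin{proof}
Let $a=a_1+\dots+a_q$. By Lemma \ref{lem:nagumo} and the assumptions on the orders,
\[
\bigl|T(f^1_{a_1},\dots,f^q_{a_q})\bigr|_{2a+2n}\leqslant C_0^{2n}\,[T]\prod_i\frac{(a_i+n)!}{n!}\,\frac{|f^i_{a_i}|_{2a_i}}{a_i!}.
\]
Now $(a_i+n)!/n!=(n+1)\cdots(n+a_i)$, so the product of these numbers is at most $(a+n)!/n!$. Multiply by $\rho^{a+n}/(a+n)!$ and sum over the $a_i$.
\end{proof}

In particular, a product which satisfies \eqref{eq:def} near $\overline D$ is bounded on $\No_\rho$, uniformly for small $\rho$. Therefore, for such a product, any analytic symbol $1+O(\hbar)$ is locally invertible in the analytic symbols, by a Neumann series.

To handle one more derivative, we choose a particular weight. Split the coordinates into $(v,z)$. Let $W$ be a bounded convex open neighborhood of $0$ in the space of $v$, and let $g_W$ be its Minkowski gauge. Set
\begin{equation}\label{eq:cone}
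\delta(v,z)=\max\bigl(0,\;1-g_W(v)-|z-z_0|/r\bigr).
\end{equation}
Then $D$ is a neighborhood of $W\times\{z_0\}$. Consider holomorphic $q$-forms in the $dv^i$, with coefficients depending on $(v,z)$. Let $d$ be the differential in $v$ and $K$ the radial homotopy operator,
\[
(K\omega)(v,z)=\int_0^1t^{q-1}\,\iota_v\,\omega(tv,z)\,dt\quad(q\geqslant1),\qquad K=0\quad(q=0).
\]
We have $K^2=0$ and $dK+Kd=\id-\si$. Here $\si$ is the restriction to $v=0$ on functions, and is zero in positive degree.

\begin{prop}\label{prop:gain}
For the weight \eqref{eq:cone}, there is $C_1$ independent of $\rho$ such that $\|K\omega\|\leqslant C_1\|\omega\|$. Furthermore, if $n\geqslant1$ and $T$ is a linear differential operator on forms, of order at most $n+1$, then
\[
\|\hbar^nKT\omega\|\leqslant C_1\,(C_0^2\rho)^n\,\frac{[T]}{n!}\,\|\omega\|.
\]
\end{prop}

\begin{proof}
On $D$ we have $\delta(tv,z)=\delta(v,z)+(1-t)g_W(v)$. Since $W$ is bounded, the contraction $\iota_v$ has norm at most $C_1g_W(v)$. This gives the first bound. It also gives, for $p\geqslant1$,
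\[
|K\omega|(v,z)\leqslant C_1|\omega|_{p+1}\int_0^1\frac{g_W(v)\,dt}{\bigl(\delta(v,z)+(1-t)g_W(v)\bigr)^{p+1}}\leqslant\frac{C_1}p\,\frac{|\omega|_{p+1}}{\delta(v,z)^p}.
\]
Take $p=2(a+n)$. By Lemma \ref{lem:nagumo},
\[
|KT\omega_a|_{2(a+n)}\leqslant\frac{C_1}{2(a+n)}\,C_0^{n+1}[T]\,\frac{(a+n+1)!}{a!\,(n+1)!}\,|\omega_a|_{2a}\leqslant C_1C_0^{2n}\,\frac{[T]}{n!}\,\frac{(a+n)!}{a!}\,|\omega_a|_{2a}.
\]
Multiply by $\rho^{a+n}/(a+n)!$ and sum over $a$.
\end{proof}

\section{Analytic star products}\label{sec:global}

The algebra in this section is that of Fedosov \cite{Fe} and Cattaneo--Felder--Tomassini \cite{CFT}. We use actual charts instead of their Taylor series, so that the norms of Section \ref{sec:norms} apply.

\subsection{Families of charts}

Let $X$ be a complex manifold of dimension $N$ with a Poisson symbol $\pi$. A \emph{family of charts} consists of a complex manifold $\Lambda$, a holomorphic vector bundle $V\to\Lambda$ of rank $N$, an open set $Y\subset\Lambda\times X$ and a holomorphic map
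\[
Y\ni(\la,z)\longmapsto\psi(\la,z)\in V_\la
\]
which is a local biholomorphism with respect to $z$. Let $\Fo^q$ be the sheaf of holomorphic $q$-forms along the fibers of $Y\to X$. Let $d$ be the differential along these fibers.

\begin{prop}\label{prop:connection}
There are an associative product $*$ on $\Fo^\bullet[[\hbar]]$ with unit $1$, a graded derivation $\Co=d+A$ of degree one, and a form $F\in\hbar\,\Fo^2[[\hbar]]$, such that
\begin{equation}\label{eq:curv}
\Co^2u=F*u-u*F,\qquad\Co F=0.
\end{equation}
On functions, $*$ is Kontsevich's product in the chart $\psi(\la,\cdot)$. The series $*$ and $A=\sum_{n\geqslant1}\hbar^nA_n$ have factorial type, with orders at most $n$ and $n+1$ at $\hbar^n$. The form $F$ is an analytic symbol. These objects are compatible with restriction to submanifolds of $\Lambda$.
\end{prop}

\begin{proof}
Trivialize $V$ and use the local coordinates $(\la,y)$, where $y=\psi(\la,z)$. Let $d_\la$ be the differential at fixed $y$. Then $d=d_\la+\xi$, where $\xi=\sum(d\psi^i)\,\partial_{y^i}$ is a one-form in $\la$ with values in the vector fields in $y$. Let $\pi_\la$ be the expression of $\pi$ in the coordinates $y$. We have
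\[
d_\la\xi+\tfrac12[\xi,\xi]=0,\qquad d_\la\pi_\la+[\xi,\pi_\la]=0,\qquad[\pi_\la,\pi_\la]=0.
\]
Thus $\xi+\hbar\pi_\la$ is a Maurer--Cartan element among forms in $\la$ with values in polyvector fields. By (K1), so is its image under $\Ko$.

This image has three components, of degree $0$, $1$ and $2$ in $\la$. They are $\star_{\pi_\la}$ minus the pointwise product, $\xi+A(\xi)$, and $\frac12F(\xi,\xi)$, with the notation \eqref{eq:series}. The last one has no term of order $\hbar^0$, by (K2). Define $*$ by extending $\star_{\pi_\la}$ with the wedge product in $\la$. Set $A=A(\xi)$ and $F=\pm\frac12F(\xi,\xi)$. The four components of the Maurer--Cartan equation say that $*$ is associative, that $\Co$ is a derivation, and that the two identities \eqref{eq:curv} hold for the appropriate sign. These are the relations used in \cite{CFT}.

A change of trivialization acts linearly on $y$ and adds a linear vector field to $\xi$. By (K1) and (K2), it does not modify $*$, $A$ or $F$. The estimates follow from Corollary \ref{cor:local}. By Lemma \ref{lem:type} they hold in any coordinates of $Y$.
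\end{proof}

\subsection{Flat sections}

We say that $\ga\in\hbar\,\Fo^1[[\hbar]]$ is \emph{flat} if
\[
G(\ga):=F+\Co\ga+\ga*\ga=0.
\]
For any $\ga$, \eqref{eq:curv} gives the Bianchi identity $\Co G+\ga*G-G*\ga=0$, where $G=G(\ga)$. Given $\ga$ and $\ga'$, define on $q$-forms
\[
\nabla u=\Co u+\ga'*u-(-1)^qu*\ga.
\]
Then $\nabla^2u=G(\ga')*u-u*G(\ga)$. If $\ga$ and $\ga'$ are flat, we call \emph{morphism} from $\ga$ to $\ga'$ any $u\in\Fo^0[[\hbar]]$ such that $\nabla u=0$. Morphisms are composed with $*$, and the inverse of an invertible morphism is a morphism.

\begin{prop}\label{prop:flat}
Let $(v,z)$ be coordinates on $Y$ near $\overline W\times\{z_0\}$, where $z$ is a system of coordinates of $X$ and $W$ is a bounded convex open neighborhood of $0$.
\begin{enumerate}
\item The equation
\begin{equation}\label{eq:gamma}
\ga=-K(F+A\ga+\ga*\ga)
\end{equation}
has a unique solution $\ga\in\hbar\,\Fo^1[[\hbar]]$. It is flat, and it is an analytic symbol near $W\times\{z_0\}$.
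\item Let $\ga,\ga'$ be flat, and assume they are analytic symbols near $\overline W\times\{z_0\}$. For any $f\in\Hol_X[[\hbar]]$ defined near $z_0$, there is a unique morphism $\tau f$ from $\ga$ to $\ga'$ such that $\si\tau f=f$. For the weight \eqref{eq:cone} with $r$ small, and then $\rho$ small, we have $\|\tau f\|\leqslant2\|f\|$. In particular, if $f$ is an analytic symbol, then so is $\tau f$ near $W\times\{z_0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $r$ so small that all the data are defined near $\overline D$. By compactness, their estimates are uniform on $D$.

1. Equation \eqref{eq:gamma} determines the coefficients of $\ga$ by induction. By Propositions \ref{prop:multi} and \ref{prop:gain},
\[
\|KF\|\leqslant C\rho,\qquad\|KA\ga\|\leqslant C\rho\|\ga\|,\qquad\|K(\ga_1*\ga_2)\|\leqslant C\|\ga_1\|\,\|\ga_2\|,
\]
with $C$ independent of small $\rho$. So for small $\rho$, the right-hand side of \eqref{eq:gamma} is a contraction of the ball of radius $2C\rho$ among the forms in $\No_\rho$ without constant term. Its fixed point is the formal solution, which is therefore an analytic symbol on $D$.

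Since $K\ga=0$, we have $Kd\ga=\ga$, so \eqref{eq:gamma} reads $KG=0$. By the Bianchi identity,
\[
G=KdG=-K(AG+\ga*G-G*\ga).
\]
The right-hand side raises the order in $\hbar$, so $G=0$.

2. Write $\nabla=d+P$. The series $P=\sum_{n\geqslant1}\hbar^nP_n$ has factorial type, and $P_n$ has order at most $n+1$. If $\nabla u=0$ and $\si u=f$, then $u-f=Kdu=-KPu$. So $u$ must be
\begin{equation}\label{eq:tau}
\tau f:=\sum_{j\geqslant0}(-KP)^jf.
\end{equation}
Conversely, $u=\tau f$ satisfies $\si u=f$ and $K\nabla u=0$. The one-form $\omega=\nabla u$ satisfies $\nabla\omega=0$, so $\omega=Kd\omega=-KP\omega$, and $\omega=0$ as before. Finally, by Proposition \ref{prop:gain}, the norm of $KP$ on $\No_\rho$ is $O(\rho)$.
\end{proof}

In the second assertion, the origin may be replaced by any point of $W$, by translation.

\begin{cor}\label{cor:product}
Let $\ga$ be a flat analytic symbol near $\{v=0\}$, and define $\tau$ with $\ga'=\ga$. Then
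\[
f\star_\ga g:=\si(\tau f*\tau g)
\]
is an analytic star product quantizing $\pi_0$.
\end{cor}

\begin{proof}
The endomorphisms of $\ga$ form an algebra with unit $1$, and $\si$ is a bijection from this algebra to $\Hol_X[[\hbar]]$. So $\star_\ga$ is associative with unit $1$. Since $\si\tau f=f$, the terms of order $0$ and $1$ of $f\star_\ga g$ are those of $\si(f*g)$. They are $fg$ and $\frac12\pi_0(df,dg)$.

Let $\mathfrak m$ be the maximal ideal of a point $(0,z_1)$. The operator $K$ raises the order of vanishing at this point by one, and $P_n$ lowers it by at most $n+1$. By \eqref{eq:tau}, the coefficient of $\hbar^n$ in $\tau$ lowers it by at most $n$. The same is true for $*$, in each argument. Hence the coefficient of $\hbar^n$ in $\tau f*\tau g$ belongs to $\mathfrak m$ whenever $f$ or $g$ vanishes to order $n+1$ at $z_1$. So the coefficient $B_n$ of $\star_\ga$ is bidifferential, of order at most $n$ in each argument.

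Let $f,g$ be bounded holomorphic functions on $\{|z-z_0|<r\}$. By Propositions \ref{prop:multi} and \ref{prop:flat}, $\|\tau f*\tau g\|\leqslant C\sup|f|\,\sup|g|$. For $|z-z_0|<r/2$, we have $\delta(0,z)\geqslant1/2$, so
\[
|B_n(f,g)(z)|\leqslant C\,(4/\rho)^n\,n!\,\sup|f|\,\sup|g|.
\]
By Lemma \ref{lem:type}, this implies \eqref{eq:def}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

We use two classical facts. A holomorphic vector bundle on a Stein manifold has a holomorphic connection, by Cartan's Theorem B. A real analytic manifold has an analytic Riemannian metric, and has Stein neighborhoods in its complexification \cite{Gr}.

\medskip\noindent\emph{Existence.}
In the real case, we extend $\pi$ and the connection to a complexification; all the constructions below commute with complex conjugation. So assume that $X$ is complex, with a holomorphic connection on $TX$. Take $\Lambda=X$, $V=TX$ and $\psi(\la,z)=\exp_\la^{-1}(z)$ near the diagonal.

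The map $(\la,z)\mapsto v=\psi(z,\la)\in T_zX$ identifies a neighborhood $Y$ of the diagonal with a fiberwise convex neighborhood of the zero section of $TX$. The operator $K$ is then globally defined, and so is the solution $\ga$ of \eqref{eq:gamma}. By Proposition \ref{prop:flat}, $\ga$ is flat and is an analytic symbol near the diagonal. Corollary \ref{cor:product} gives an analytic star product $\star_\ga$ on $X$.

\medskip\noindent\emph{Independence of the connection.}
We first keep $\psi$ and consider two flat forms $\ga,\ga'$, both analytic near the diagonal. Let $u=1+O(\hbar)$ be the morphism from $\ga$ to $\ga'$ such that $\si u=1$. It is globally defined, by uniqueness. Both $u$ and its inverse are analytic symbols near the diagonal. So
\[
f\longmapsto\si(u*\tau f*u^{-1})
\]
is an isomorphism from $\star_\ga$ to $\star_{\ga'}$ which preserves $\Sy_X$. Its inverse has the same form.

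Now let $\psi^0$ and $\psi^1$ come from two connections. They have the same $1$-jet in $z$ along the diagonal. Hence $(1-t)\psi^0+t\psi^1$ is a family of charts with $\Lambda=X\times\C$, defined near the set where $\la=(z,t)$. Use the fiber coordinates $(v,t)$, with $v$ defined by $\psi^0$, and solve \eqref{eq:gamma} with the radial homotopy in $(v,t)$. Apply Proposition \ref{prop:flat} with $W=\{|v|<\ep,\ |t|<3\}$. We get a flat form $\hat\ga$ which is analytic near $\{v=0,\ |t|<3\}$. Its restrictions $\ga^0,\ga^1$ to $t=0$ and $t=1$ are flat for $\psi^0$ and $\psi^1$.

Given $f$, take the endomorphism of $\hat\ga$ which equals $f$ at $(v,t)=(0,0)$, and let $Ef$ be its restriction to $(v,t)=(0,1)$. Then $E$ is an isomorphism from $\star_{\ga^0}$ to $\star_{\ga^1}$. By the second assertion of Proposition \ref{prop:flat}, centered at $(0,0)$ and then at $(0,1)$, both $E$ and $E^{-1}$ preserve $\Sy_X$.

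These isomorphisms are the identity modulo $\hbar$. Each of their coefficients is built from finitely many differential operators, homotopy operators and restrictions. So it lowers the order of vanishing along a fiber $\{z=z_1\}$ by a bounded amount, and it is a differential operator. Composing the isomorphisms proves the second assertion of the theorem.

\medskip\noindent\emph{Algebroids.}
Let $X$ be any complex manifold. Let $\Lambda$ be a Stein neighborhood of the diagonal in $X\times\overline X$, and $V$ the pull-back of $TX$ by the first projection. Choose a holomorphic connection on $V$. For each $w\in\overline X$, it restricts to a connection on the tangent bundle of $\{x:(x,w)\in\Lambda\}$. Let $\psi((x,w),\cdot)$ be the inverse of the exponential map of this connection at $x$. This is a family of charts on a neighborhood $Y$ of the image of
\[
j:X\to\Lambda\times X,\qquad j(z)=((z,\bar z),z).
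\]

Define a prestack on $X$, as is usual for Maurer--Cartan elements \cite{BGNT}. The objects over $U$ are the germs along $j(U)$ of flat forms which are analytic symbols. The arrows are the germs along $j(U)$ of morphisms which are analytic symbols. This prestack is linear over the ring of analytic symbols with constant coefficients.

Near $j(z_0)$, use the coordinates $z$ and $v=(x-z,\,w-\bar z_0)$. By the first assertion of Proposition \ref{prop:flat}, objects exist locally. By the second, two objects are locally related by a morphism $1+O(\hbar)$, which is invertible. So the associated stack is an algebroid.

It remains to identify the endomorphisms of an object $\ga$ near $z_0$. Choose a ball $W$ such that $\ga$ is analytic near $\overline W\times\{z_0\}$. For $z_1$ close to $z_0$, we have $j(z_1)=(v_1,z_1)$ with $v_1\in W$. Apply Proposition \ref{prop:flat} centered at $v_1$. It shows that any analytic endomorphism defined near $j(z_1)$ extends uniquely to an analytic endomorphism near $W\times\{z_1\}$. Applied at $0$, the same proposition shows that these extensions are exactly the $\tau f$, with $f$ a germ of $\Sy_X$ at $z_1$. So the sheaf of endomorphisms is isomorphic to $(\Sy_X,\star_\ga)$ near $z_0$. We conclude with Corollary \ref{cor:product}. \qed

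\section{Normal form}\label{sec:normal}

We now prove Theorem \ref{th:normal}. The main step is a division in twice as many variables, in the spirit of the division theorems of \cite{SKK}. It expresses $E$ by a Neumann series.

\medskip\noindent\emph{Formal existence.}
By (K1), there are a formal Poisson structure $\pi$ on the polydisc and an equivalence $E$ from $\star$ to $\star_\pi$. Suppose that $Ex^i=x^i+\hbar^nZ^i+O(\hbar^{n+1})$ for some $n\geqslant1$, and let $Z=\sum Z^i\partial_i$. The gauge action of $-\hbar^nZ$ sends $\pi$ to a formal Poisson structure $\pi'$. The morphism $\Ko$ lifts it to an equivalence from $\star_\pi$ to $\star_{\pi'}$ of the form $\id-\hbar^nZ+O(\hbar^{n+1})$. Composing with $E$ removes the term of order $n$. The process converges $\hbar$-adically, so we may assume that $Ex^i=x^i$.

\medskip\noindent\emph{Division.}
Consider series $w(x,y)$ in two sets of variables, and put $v=y-x$. Let $L^i$ be the operator $x^i\star_\pi\cdot$ acting in $x$. Let $R^i$ be the operator $\cdot\star y^i$ acting in $y$. Then
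\[
R^i-L^i=v^i+Q^i,\qquad Q^i=O(\hbar).
\]
The map $f(x)g(y)\mapsto Eg\star_\pi f$ is a series of bidifferential operators. So it extends to a linear map $\mu$ defined for all $w$, each coefficient of which depends on a finite jet of $w$ along the diagonal. Since $E(g\star x^i)=Eg\star_\pi x^i$, we have $\mu\circ(R^i-L^i)=0$. Moreover $\mu(f(x))=f$ and $\mu(g(y))=Eg$.

In the variables $(x,v)$, let $\si$ be the restriction to $v=0$ and
\[
H_iw=\frac{w(x,v^1,\dots,v^i,0,\dots,0)-w(x,v^1,\dots,v^{i-1},0,\dots,0)}{v^i},
\]
so that $w=\si w+\sum v^iH_iw$. For any $g$, the equation
\begin{equation}\label{eq:division}
w=g(y)-\sum_iQ^iH_iw
\end{equation}
has a unique formal solution. It satisfies $g(y)=\si w+\sum(R^i-L^i)H_iw$. Applying $\mu$, we obtain
\begin{equation}\label{eq:E}
Eg=\si w.
\end{equation}

\medskip\noindent\emph{The equation for $\pi$.}
Let $c^{ij}=\hbar^{-1}(x^i\star x^j-x^j\star x^i)$. This is an analytic symbol, and
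\[
Ec^{ij}=\hbar^{-1}(x^i\star_\pi x^j-x^j\star_\pi x^i)=\pi^{ij}+\sum_{n\geqslant1}\hbar^nJ^{ij}_n(\pi,\dots,\pi).
\]
Here $J_n$ is the $(n+1)$-linear operator obtained from $T^0_{n+1}$ by inserting two coordinates. Only the graphs with exactly one edge to each ground vertex contribute to it. So by Theorem \ref{th:graphs}, $J_n$ has order at most $n$ in each argument, total order $2n$, and $[J_n]\leqslant C^nn!$.

Let $w=(w^{ij})$ be the solution of \eqref{eq:division} for $g=c=(c^{ij})$. We write $Q^i(\pi)$ to record the dependence on $\pi$. By \eqref{eq:E}, the pair $(w,\pi)$ solves
\begin{equation}\label{eq:system}
\begin{aligned}
w&=c(y)-\sum_iQ^i(\pi)H_iw,\\
\pi&=c(x)-\si\sum_iQ^i(\pi)H_iw-\sum_{n\geqslant1}\hbar^nJ_n(\pi,\dots,\pi).
\end{aligned}
\end{equation}
This system makes sense for any matrix $\pi$ of series, and it determines the coefficients of $(w,\pi)$ by induction. With \eqref{eq:E}, this proves that $(\pi,E)$ is unique.

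\medskip\noindent\emph{Estimates.}
For $r$ small, take the weight
\[
\delta(x,v)=\min\Bigl(\tfrac12,\ \max\bigl(0,\ 1-r^{-1}\max_i(|x^i|,|v^i|)\bigr)\Bigr).
\]
For $0<s\leqslant1/2$, the set $\{\delta\geqslant s\}$ is a polydisc of radius at least $r/2$. By the maximum principle on these polydiscs, $H_i$ has norm at most $4/r$ on $\No_\rho$. Clearly $\si$ has norm at most $1$.

The operator $Q^i(\pi)$ has two parts. The part $R^i-y^i$ does not depend on $\pi$, and its norm is $O(\rho)$ by \eqref{eq:def} and Proposition \ref{prop:multi}. The other part is, up to sign,
\[
(L^i-x^i)u=\sum_{n\geqslant1}\hbar^nT^0_n(\pi,\dots,\pi;x^i,u).
\]
In the variables $(x,v)$, the derivatives of $u$ become $\partial_x-\partial_v$. This does not change the orders, and multiplies $[T^0_n]$ by at most $2^n$. So Theorem \ref{th:graphs} and Proposition \ref{prop:multi} give
\[
\|\hbar^nT^0_n(\pi^1,\dots,\pi^n;x^i,u)\|\leqslant(C\rho)^n\|u\|\prod_{l=1}^n\|\pi^l\|,\qquad
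\|\hbar^nJ_n(\pi^0,\dots,\pi^n)\|\leqslant(C\rho)^n\prod_{l=0}^n\|\pi^l\|,
\]
with $C$ independent of $n$ and $\rho$.

Fix a number $b$ larger than $1+\|c(x)\|$ and $1+\|c(y)\|$ for all small $\rho$. On the ball $\|w\|,\|\pi\|\leqslant b$, the terms of \eqref{eq:system} other than $c$ have size $O(\rho)$ and Lipschitz constant $O(\rho)$. So for small $\rho$ the system has a solution in this ball. It coincides with the formal solution. Hence $\pi$ is an analytic symbol on the polydisc of radius $r$.

By Corollary \ref{cor:local}, $\star_\pi$ is now an analytic star product on this polydisc. Let $g$ be a germ of analytic symbol at one of its points. Center the weight at this point and reduce $r$. Then $\sum Q^iH_i$ has norm $O(\rho)$ on $\No_\rho$, so \eqref{eq:division} is solved in $\No_\rho$ by a Neumann series. By \eqref{eq:E}, $Eg$ is an analytic symbol. This last argument only uses that the two products are analytic and that $E$ fixes the coordinates. So it also applies to $E^{-1}$. \qed

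\section{Appendix}

\subsection{Optimality and truncation}

The computation of the principal symbol in the next proof is standard for star products with the orders \eqref{eq:def}, which are called natural in \cite{GR}.

\begin{prop}\label{prop:sharp}
Let $\star$ be a star product such that $B_n$ has order at most $n$ in each argument. Assume that $\pi_0(p)\neq0$. Then there are functions $f,g$ vanishing at $p$ and $\kappa\neq0$ such that $B_n(f^n,g^n)(p)=\kappa^nn!$ for all $n$.
\end{prop}

\begin{proof}
Let $\be_n(\xi,\eta)$ be the part of bidegree $(n,n)$ of the symbol of $B_n$ at $p$. The terms of highest total order in the associativity relation give
\[
\sum_{i+j=n}\be_i(\xi+\eta,\zeta)\,\be_j(\xi,\eta)=\sum_{i+j=n}\be_i(\xi,\eta+\zeta)\,\be_j(\eta,\zeta).
\]
Keep the part of degree $(n-1,1,n)$ in $(\xi,\eta,\zeta)$, then set $\eta=\xi$. We get $n\be_n=\be_{n-1}\be_1$, so $\be_n=\be_1^n/n!$. If $f(p)=g(p)=0$, it follows that
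\[
B_n(f^n,g^n)(p)=n!^2\,\be_n(df,dg)=n!\,\be_1(df,dg)^n.
\]
Finally $\be_1\neq0$, because its antisymmetrization is $\pi_0(p)$.
\end{proof}

For a number $\hbar>0$, set $f\star^{\ep}g=\sum_{n\leqslant\ep/\hbar}\hbar^nB_n(f,g)$. The following is the analogue of the product rule for partial sums in \cite[Section 6.1]{Ch}.

\begin{prop}\label{prop:trunc}
Let $\star$ be an analytic star product and $U''\Subset U$ open sets of $X$. If $\ep>0$ is small enough, there are $C,c>0$ such that for $0<\hbar\leqslant1$ and all holomorphic $f,g,h$ bounded by $1$ on $U$,
\[
\sup_{U''}\bigl|(f\star^\ep g)\star^\ep h-f\star^\ep(g\star^\ep h)\bigr|\leqslant Ce^{-c/\hbar}.
\]
\end{prop}

\begin{proof}
Let $m=\lfloor\ep/\hbar\rfloor$. By associativity of $\star$, the difference is the sum of the terms $\hbar^{i+j}\bigl(B_i(B_j(f,g),h)-B_i(f,B_j(g,h))\bigr)$ with $i,j\leqslant m<i+j$. Apply Lemma \ref{lem:type} twice, with an intermediate open set. Each term is bounded on $U''$ by $2C^{i+j+2}\,i!\,j!\,\hbar^{i+j}\leqslant2C^2(C\ep)^{i+j}$. If $C\ep<1$, the sum is at most $2C^2(m+1)^2(C\ep)^{m+1}$.
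\end{proof}

\subsection{Loop expansion}

Let $\pi=\pi_0$ be a Poisson structure on an open set of $\C^N$. Fix the two ground points at $0$ and $1$. Then $W_\Gamma$ is a product over the connected components of the subgraph spanned by the aerial vertices. So is $e^{-(p+q)\cdot x}\,\Ko_\Gamma(\pi,\dots,\pi)(e^{p\cdot x},e^{q\cdot x})$. The exponential formula therefore gives
\[
e^{p\cdot x}\star_\pi e^{q\cdot x}=\exp\Bigl((p+q)\cdot x+\sum_{\ell\geqslant0}\hbar^{\ell-1}S_\ell(x,\hbar p,\hbar q)\Bigr).
\]
Here $S_\ell$ is a formal series in $(p,q)$, given by the graphs whose aerial subgraph is connected and has $\ell$ loops. The convergence of $S_0$ was proved in \cite{CDF}. For the geometry of the first terms, see also \cite{CL}.

\begin{prop}\label{prop:loops}
For any point $x_0$, all the $S_\ell$ converge on a common neighborhood of $(x_0,0,0)$, and $\sum\hbar^\ell S_\ell$ is an analytic symbol there.
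\end{prop}

\begin{proof}
The part of $S_\ell$ of degree $k$ in $(p,q)$ comes from graphs with $n=k+\ell-1$ aerial vertices, $k$ edges to the ground and $n+\ell-1$ other edges. There are at most $3^{2n}$ ways to choose the edges ending at each ground vertex. Count the targets of the other edges by in-degrees, as in Theorem \ref{th:graphs}. For $x$ near $x_0$, this part is then bounded by
\[
C^n\,\frac{(n+\ell-1)!}{n!}\,\max(|p|,|q|)^k\leqslant C^n\,2^{n+\ell}\,\ell!\,\max(|p|,|q|)^k.
\]
For $(p,q)$ in a small ball independent of $\ell$, the sum over $k$ is at most $(C')^{\ell+1}\ell!$.
\end{proof}

\end{document}
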